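\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Prob}{Prob}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{con}[theorem]{Conjecture}
\theoremstyle{definition}
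\newtheorem{definition}[theorem]{Definition}

\title{The Hasse principle for random Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G12 (11D45, 11G35, 11P21, 14G05)}
\keywords{Hasse principle, conic bundles, rational points, geometry of numbers}

\begin{document}

\begin{abstract}
We prove that $100\%$ of the rationally connected hypersurfaces of given multidegree in a product of projective spaces satisfy the Hasse principle over $\QQ$, as conjectured by Fisher, Ho and Park. Under a positivity hypothesis, we reach the same conclusion for conic bundles and other fibrations in Fano hypersurfaces over any rational base.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A conjecture of Colliot-Th\'el\`ene \cite{CT} predicts that the Brauer--Manin obstruction accounts for every failure of the Hasse principle on a smooth projective rationally connected variety. This is out of reach for most individual varieties, and so one asks what can be proved for a random member of a family. Poonen and Voloch \cite{PV} conjectured that $100\%$ of the Fano hypersurfaces of given degree in $\PP^n$ satisfy the Hasse principle. This was proved by Browning, Le Boudec and Sawin \cite{BLS} in dimension at least $3$, and recently by Browning and Zanoli \cite{BZ} for cubic surfaces.

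Much less is known about varieties that are only fibred in Fano varieties, the basic examples being conic bundles. Over $\PP^1$, Colliot-Th\'el\`ene's conjecture for conic bundles follows from Schinzel's hypothesis (see \cite{CTSD}). Unconditional results need the degenerate fibres to be few, or to be defined over fields of very small degree, as in \cite{BMS}. The statistical theory has concentrated on the diagonal equations
\begin{equation}\label{eq:diagonal}
f_0(t)x_0^2+f_1(t)x_1^2+f_2(t)x_2^2=0,
\end{equation}
with $f_0,f_1,f_2\in\ZZ[t]$. Skorobogatov and Sofos \cite{SS} showed that a positive proportion of these are soluble, and Frei and Sofos \cite{FS} have now established the Hasse principle for $100\%$ of them. There are related results for norm form equations in \cite{BST} and \cite{Diao}.

Our starting point is the family of hypersurfaces of multidegree $\mathbf d=(d_1,\dots,d_k)$ in $\PP^{n_1}\times\dots\times\PP^{n_k}$, where $d_i,n_i\geq 1$. A smooth member is rationally connected precisely when $d_i\leq n_i$ for some $i$, whereas the Fano range demands this for every $i$. Write $V_F$ for the hypersurface defined by an integral form $F$ of multidegree $\mathbf d$, and $|F|$ for the largest modulus of its coefficients. Put
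$$
r_{\mathbf d,\mathbf n}(A)=\frac{\#\{F: |F|\leq A,\ V_F(\QQ)\neq\emptyset\}}{\#\{F:|F|\leq A\}}.
$$
For a place $v$ of $\QQ$, let $c_v$ be the probability that $V_F(\QQ_v)\neq\emptyset$, when the coefficients are drawn uniformly from $\ZZ_p$ if $v=p$, and from $[-1,1]$ if $v=\infty$. Fisher, Ho and Park \cite[Conjecture 1.2(ii)]{FHP} conjectured that in the whole rationally connected range $100\%$ of the everywhere locally soluble hypersurfaces have a rational point, so that $r_{\mathbf d,\mathbf n}(A)\to\prod_v c_v$. They showed that this would follow from Colliot-Th\'el\`ene's conjecture. The case $k=1$ is the conjecture of Poonen and Voloch, and our first result settles all the others.

\begin{theorem}\label{t:products}
Let $k\geq 2$ and suppose that $d_i\leq n_i$ for some $i$. Then $100\%$ of the everywhere locally soluble hypersurfaces of multidegree $\mathbf d$ in $\PP^{n_1}\times\dots\times\PP^{n_k}$ have a rational point, and
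$$
\lim_{A\to\infty}r_{\mathbf d,\mathbf n}(A)=\prod_v c_v>0.
$$
\end{theorem}

The hardest case is when the only Fano fibres available are conics. By a theorem of Serre \cite{Serre}, a conic with coefficients of size $A$ is soluble with probability $O((\log A)^{-1/2})$, so that no fixed collection of fibres can supply the rational points. In this case we have the following result, in which the base may have any dimension.

\begin{theorem}\label{t:conics}
Let $m\geq 1$ and let $e_0,e_1,e_2$ be positive integers of the same parity. Consider the conic bundles over $\PP^m$ given by
$$
\sum_{0\leq i\leq j\leq 2}f_{ij}(t_0,\dots,t_m)x_ix_j=0,
$$
where $f_{ij}$ runs over the forms of degree $(e_i+e_j)/2$ with integer coefficients in $[-A,A]$. As $A\to\infty$, a positive proportion of them are everywhere locally soluble. Of these, $100\%$ have a solution in non-zero integer vectors $t,x$ with
$$
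|t|\leq(\log A)^C,\qquad |x|\leq A(\log A)^C,
$$
where $C$ depends only on $m,e_0,e_1,e_2$.
\end{theorem}

When $m=1$, the equations \eqref{eq:diagonal} form a subfamily of positive codimension on which the discriminant is reducible. Thus Theorem \ref{t:conics} neither follows from nor implies the theorem of Frei and Sofos.

Both results are instances of a single statement. Let $Z$ be a smooth projective variety over $\QQ$ which is birational over $\QQ$ to $\PP^m$, with $m\geq1$. Let $\cE$ be a vector bundle of rank $n+1$ on $Z$, let $\cL$ be a line bundle, and let $2\leq d\leq n$. We write $\pi:Y\to Z$ for the bundle of lines in $\cE$, and we put
$$
\cW=\Sym^d(\cE^\vee)\otimes\cL.
$$
We assume that $\cW$ is {\em very ample}, by which we mean that over $\overline\QQ$ its global sections surject onto its sections over any subscheme of length $2$. Choose a basis of $H^0(Z,\cW)$, with $N$ elements, say. It embeds $Y$ in $\PP^{N-1}$, and each non-zero $F\in\ZZ^N$ defines a hyperplane section $V_F\subset Y$. For general $F$ this is smooth, and its generic fibre over $Z$ is a Fano hypersurface of degree $d$ in $\PP^n$. We define $|F|$ and $c_v$ as before. We also fix a projective embedding of $Z$. On any projective space, we write $H$ for the Euclidean height and $\dist_v$ for the usual $v$-adic distance, which is recalled in \eqref{eq:dist}.

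\begin{theorem}\label{t:main}
Under these assumptions the following hold.
\begin{itemize}
\item[(i)] The set of $F\in\ZZ^N$ with $V_F(\QQ)\neq\emptyset$ has density $\prod_vc_v>0$.
\item[(ii)] There is a constant $C$ such that, for any finite set of places $S$ and any $\vartheta>0$, the following is true for all but $o(A^N)$ of the $F$ with $|F|\leq A$. If $V_F$ is everywhere locally soluble and $(y_v)\in\prod_{v\in S}V_F(\QQ_v)$, then there exists $y\in V_F(\QQ)$ such that $\dist_v(y,y_v)<\vartheta$ for all $v\in S$, and
\begin{equation}\label{eq:heights}
H(\pi(y))\leq(\log A)^C,\qquad H(y)\leq A^{d/(n+1-d)}(\log A)^C.
\end{equation}
\end{itemize}
\end{theorem}

Taking $S=\emptyset$ gives the Hasse principle for $100\%$ of the $V_F$. We have not sought a rate of convergence, nor the best value of $C$. Serre's estimate suggests the following for conic bundles.

\begin{con}
For $100\%$ of the everywhere locally soluble conic bundles in Theorem \ref{t:conics}, the least $|t|$ with a soluble fibre is $(\log A)^{1/(2m+2)+o(1)}$.
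\end{con}

The theorems are proved in Section \ref{s:proofs}, by a second moment argument over a carefully chosen finite subset of $Y(\QQ)$. Following \cite{BLS}, we compare the number of these points on $V_F$ with a localised count, which is studied in Section \ref{s:local}. From Zanoli \cite{Zanoli} and Browning--Zanoli \cite{BZ} we take the idea of keeping only points that are cut out by small linear forms, and as in \cite{FS} we give the coefficients Gaussian weights. For conics the second moment on a single fibre is inevitably too large. The main point of the proof is that, for exactly the right choice of height in each fibre, it is too large by only a power of $\log A$. Distinct fibres are almost independent, and so this loss is absorbed once the points are spread over a larger power of $\log A$ fibres. The points are constructed in Section \ref{s:lattices} and the second moment is estimated in Section \ref{s:moment}.

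\section{Local solubility}\label{s:local}

We work in the setting of Theorem \ref{t:main}. Implied constants may depend on its data and on the choices made in this paragraph and the next. We choose a flat projective model $\cZ\subset\PP^r_\ZZ$ of $Z$ to which $\cE$ and $\cL$ extend as vector bundles. (Suitable twists of $\cE$ and $\cL$ are globally generated, and so one may take the closure of $Z$ in the product of a projective space and two Grassmannians.) Heights on $Z$ will refer to this embedding, which only affects the value of $C$ in \eqref{eq:heights}. After multiplying our basis by an integer, we may assume that it consists of sections of $\cW$ over $\cZ$. We also fix smooth Euclidean metrics on $\cE$ and $\cL$ over $Z(\RR)$.

Choose a dense open set $U\subset\PP^m$ and an open immersion $\varphi:U\to Z$, given by integral forms $\varphi_0,\dots,\varphi_r$ with no common zero on $U$. Put $Y^\circ=\pi^{-1}(\varphi(U))$. By Bertini's theorem there is a non-zero form $\Delta$ such that, whenever $\Delta(F)\neq0$, the hyperplane $F$ meets $Y$ transversally and $V_F\cap Y^\circ$ is Zariski dense in $V_F$.

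For $y\in\PP^{N-1}(\QQ)$ we let $\nu(y)\in\ZZ^N$ be a primitive representative, so that $H(y)=\|\nu(y)\|$. For $y\in\PP^{N-1}(\QQ_v)$ we let $\nu_v(y)$ be a representative of norm $1$, using the Euclidean norm if $v=\infty$ and the maximum norm otherwise. The formula
\begin{equation}\label{eq:dist}
\dist_v(y,y')=\|\nu_v(y)\wedge\nu_v(y')\|_v
\end{equation}
defines a metric, which is an ultrametric for finite $v$. For rational points $y\neq y'$ we put
\begin{equation}\label{eq:R}
G(y,y')=\prod_p\dist_p(y,y')^{-1},\qquad R(y,y')=\frac{G(y,y')}{\dist_\infty(y,y')},
\end{equation}
and we set $G(y,y)=0$. Thus $G(y,y')$ is the greatest common divisor of the coordinates of $\nu(y)\wedge\nu(y')$. The same notation will be used in $\PP^r$.

We define a probability measure $\mu_v$ on $Y(\QQ_v)$ as follows. Choose $u\in\PP^m(\QQ_v)$ uniformly, put $t=\varphi(u)$, and then choose a line in the fibre of $\cE$ at $t$ uniformly. Here uniform means invariant under the orthogonal group if $v=\infty$, and under the automorphisms of the underlying $\ZZ_p$-lattice if $v=p$. On trivialising $\cE$ locally, we see that $\mu_v$ has a continuous positive density in any analytic chart on $Y^\circ(\QQ_v)$.

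Until the end of Section \ref{s:moment} we fix a finite set of places $S$ and an open ball $O_v\subset Y(\QQ_v)$ for each $v\in S$. For $v\notin S$ we put $O_v=Y(\QQ_v)$. Let $f_v:Y(\QQ_v)\to[0,1]$ be a continuous function which is positive exactly on $O_v$, and which is the indicator function of $O_v$ when $v$ is finite. Given an integer $M\geq2$, we put
\begin{equation}\label{eq:Q}
Q=M!,\qquad \ve=M^{-2}.
\end{equation}
Let $\cB_\infty=[-1,1]^N$ and $\cB_p=\ZZ_p^N$, with their uniform probability measures. On these spaces we introduce the local densities
\begin{align*}
\sigma_\infty(F)&=\ve^{-1}\int f_\infty(y)\exp\left(-\pi\ve^{-2}(F\cdot\nu_\infty(y))^2\right)\mathrm d\mu_\infty(y),\\
\sigma_p(F)&=|Q|_p^{-1}\int f_p(y)\boldsymbol 1_{|F\cdot\nu_p(y)|_p\leq|Q|_p}\,\mathrm d\mu_p(y).
\end{align*}
We first show that local solubility usually keeps them away from $0$.

\begin{lemma}\label{l:lower}
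Let $v$ be a place and let $\xi>0$. There exist $c>0$ and a closed set $\cC_v\subset\cB_v$ of measure less than $\xi$, both independent of $M$, such that $\sigma_v(F)\geq c$ whenever $F\in\cB_v\setminus\cC_v$ and $V_F(\QQ_v)\cap O_v\neq\emptyset$. Moreover, the set of $F\in\cB_v$ with $V_F(\QQ_v)\cap O_v\neq\emptyset$ has a boundary of measure $0$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of $F\in\cB_v$ such that $\Delta(F)\neq0$ and $V_F(\QQ_v)$ meets $O_v$. Take $F_0\in\Omega$. Since $V_{F_0}$ is smooth, the implicit function theorem provides a point $y_0\in V_{F_0}(\QQ_v)\cap O_v$ lying on $Y^\circ$. Choose $\nu_v(y)$ analytically near $y_0$. The function $F_0\cdot\nu_v(y)$ has non-zero differential at $y_0$, and we complete it to a system of local coordinates by functions $w_2,\dots,w_{m+n}$ vanishing at $y_0$. For all $F$ near $F_0$, the map
$$
y\mapsto\left(F\cdot\nu_v(y),w_2(y),\dots,w_{m+n}(y)\right)
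$$
is then a chart on a fixed small neighbourhood of $y_0$. Its Jacobian is bounded and its image contains a fixed ball around $0$. On this neighbourhood $f_v$ and the density of $\mu_v$ are bounded below. Hence $\Omega$ is open in $\cB_v$, and the set on which $|F\cdot\nu_v(y)|_v\leq\rho$ has $f_v\mu_v$-measure $\gg_{F_0}\rho$, uniformly for $F$ near $F_0$ and $0<\rho\leq1$. It follows that $\sigma_v$ is bounded below on each compact subset of $\Omega$, independently of $M$.

If $v$ is finite then $O_v$ is compact, so that $\Delta$ vanishes on the boundary of $\Omega$. If $v=\infty$ then $\Omega$ is semialgebraic. In both cases the boundary of $\Omega$ has measure $0$, which gives the last assertion. Now choose an open set $\Omega'$, with compact closure in $\Omega$, such that $\Omega\setminus\Omega'$ has measure less than $\xi$. We may take $\cC_v=(\overline\Omega\setminus\Omega')\cup\{\Delta=0\}$.
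\end{proof}

The large primes will be controlled through the quantities
$$
\gamma_p=\iint\frac{\mathrm d\mu_p(y)\,\mathrm d\mu_p(y')}{\dist_p(y,y')}\in[1,\infty].
$$

\begin{lemma}\label{l:padic}
If $p\notin S$ then $\sigma_p$ has mean $1$ and mean square at most $\gamma_p$ on $\cB_p$. Moreover, $c_p\geq\gamma_p^{-1}$ for every prime $p$.
\end{lemma}

\begin{proof}
Write $|Q|_p=p^{-j}$. The congruence $F\cdot\nu_p(y)\equiv0\bmod p^j$ holds with probability $p^{-j}$. It holds for both $y$ and $y'$ with probability $p^{-2j}\min\{p^j,\dist_p(y,y')^{-1}\}$. Integrating over $y$ and $y'$ proves the first claim. For the second we take $S=\emptyset$. By the Cauchy--Schwarz inequality, $\sigma_p(F)>0$ with probability at least $\gamma_p^{-1}$, and for such $F$ the congruence has a solution $y\in Y(\QQ_p)$. We conclude by letting $M\to\infty$ and using the compactness of $Y(\QQ_p)$.
\end{proof}

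\section{Lattices and good points}\label{s:lattices}

For a Euclidean lattice $\Lambda$ we write $\lambda_1(\Lambda)$ and $\lambda_{\max}(\Lambda)$ for the first and last successive minima. We use the basic theory of reduced bases and successive minima as found in \cite{Cassels}. In particular, the dual lattice satisfies $\lambda_1(\Lambda^\vee)\geq\lambda_{\max}(\Lambda)^{-1}$. If $\Lambda$ has rank $k$ then
\begin{equation}\label{eq:packing}
\#\{z\in\Lambda:0<\|z\|\leq X\}\ll_k\left(X/\lambda_1(\Lambda)\right)^k
\end{equation}
for all $X>0$. Moreover, if $\mathscr K\subset\Lambda\otimes\RR$ is a symmetric convex body containing the ball of radius $\lambda_{\max}(\Lambda)$, then
\begin{equation}\label{eq:volume}
\#(\Lambda\cap\mathscr K)\ll_k\frac{\operatorname{vol}\mathscr K}{\det\Lambda}.
\end{equation}
We also need the following standard consequence of Poisson summation.

\begin{lemma}\label{l:poisson}
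Let $\Lambda$ have rank $k$ and let $X\geq\lambda=\lambda_{\max}(\Lambda)$. Then
$$
\sum_{z\in\Lambda}e^{-\pi\|z\|^2/X^2}=\frac{X^k}{\det\Lambda}\left(1+O_k\left(\frac{\lambda}{X}\right)\right).
$$
\end{lemma}

\begin{proof}
The sum equals $X^k(\det\Lambda)^{-1}\sum_{w\in\Lambda^\vee}e^{-\pi X^2\|w\|^2}$. Every non-zero $w$ has norm at least $1/\lambda$. By \eqref{eq:packing}, these $w$ contribute $\ll\sum_{j\geq1}j^ke^{-\pi j^2X^2/\lambda^2}\ll\lambda/X$ to the dual sum.
\end{proof}

Each $t\in Z(\QQ)=\cZ(\ZZ)$ gives rise to Euclidean lattices $E_t=t^*\cE$ and $t^*\cL=\ZZ l_t$. We put $\delta_t=\det E_t$. The lattice $W_t=t^*\cW$ consists of the forms of degree $d$ on $E_t$ with coefficients in $\ZZ l_t$, and we measure these by their supremum on the unit sphere. Restriction to the fibre is a homomorphism $\ZZ^N\to W_t$, written $F\mapsto F_t$. From now on $C$ denotes a constant whose value may change between occurrences.

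\begin{lemma}\label{l:uniform}
There is an integer $D\geq1$ such that the following hold for all $t\in Z(\QQ)$.
\begin{itemize}
\item[(i)] The image of $\ZZ^N\to W_t$ contains $DW_t$. Over $\RR$ this map has norm $O(1)$, and it has a right inverse of norm $O(1)$.
\item[(ii)] The lattice $E_t$ has a basis which, together with its dual basis, consists of vectors of norm $O(H(t)^C)$. Moreover, $\|l_t\|^{\pm1}\ll H(t)^C$.
\item[(iii)] If $y,y'\in Y(\QQ)$ lie over $t,t'$, then
$$
G(y,y')\mid DG(t,t')\quad\text{and}\quad\dist_\infty(y,y')\gg\dist_\infty(t,t').
$$
\end{itemize}
\end{lemma}

\begin{proof}
Since $\cW$ is globally generated on $Z$, the cokernel of $\cO_\cZ^N\to\cW$ is a coherent sheaf vanishing on the generic fibre. It is therefore killed by a positive integer. The statements over $\RR$ in (i) follow from the compactness of $Z(\RR)$.

For a large fixed $j$, the twists by $\cO(j)$ of $\cE$, $\cL$ and their duals are generated on $\cZ$ by finitely many global sections, and these are bounded on $Z(\RR)$. The lattice $t^*\cO(-1)$ has a generator of norm $H(t)$. Hence $E_t$, $\ZZ l_t$ and their duals are generated by vectors of norm $O(H(t)^j)$, and any reduced basis of $E_t$ satisfies (ii).

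For all but finitely many $p$, the map $\pi$ extends to the closure of $Y$ in $\PP^{N-1}_{\ZZ_p}$. It then preserves congruences, so that $\dist_p(t,t')\leq\dist_p(y,y')$. At each remaining place $\pi$ is an analytic map on a compact manifold, and so it is Lipschitz. This proves (iii).
\end{proof}

The rational points of $Y$ over $t$ are the classes $[x]$ of primitive vectors $x\in E_t$. For two such vectors, let $G(x,x')$ be the largest integer dividing the image of $x'$ in $E_t/\ZZ x$, with $G(x,\pm x)=0$.

\begin{lemma}\label{l:fibre}
Let $x,x'\in E_t$ be primitive, and put $y=[x]$ and $y'=[x']$. Then
$$
H(y)\asymp\frac{\|x\|^d}{\|l_t\|},\qquad G(y,y')\mid DG(x,x'),\qquad\dist_\infty(y,y')\gg\sin\angle(x,x').
$$
\end{lemma}

\begin{proof}
There is an integer $g$ such that $F_t(x)=g\,(F\cdot\nu(y))\,l_t$ for all $F$. Evaluation at $x$ maps $W_t$ onto $\ZZ l_t$. Thus Lemma \ref{l:uniform}(i) shows that $g\mid D$, and that the functional $F\mapsto F_t(x)$ has norm $\asymp\|x\|^d$. This gives the first estimate. By the same lemma, the transpose of $F\mapsto F_t$ alters the sines of angles by at most a bounded factor. The third estimate follows, since the $d$th tensor powers of $x$ and $x'$ make an angle whose cosine is $\cos^d\angle(x,x')$.

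For the divisibility, choose coordinates $z_0,\dots,z_n$ on $E_t$ in which $x=(1,0,\dots,0)$ and $x'=(a,b,0,\dots,0)$, where $b=G(x,x')$. Pick integers with $aa'+bb'=1$. The form $s=z_1(a'z_0+b'z_1)^{d-1}l_t$ vanishes at $x$ and takes the value $bl_t$ at $x'$. Writing $Ds=F_t$, we find that $F\cdot\nu(y)=0$ and that $F\cdot\nu(y')$ divides $Db$. The first equation forces $G(y,y')\mid F\cdot\nu(y')$, as required.
\end{proof}

We can now describe the points that will be counted. Assume that $A$ is large, and put
\begin{equation}\label{eq:KT}
K=\log A,\qquad T=K^{2N+n^2+1}.
\end{equation}
We only consider $t\in Z(\QQ)$ of the shape $\varphi(u)$, with $u\in\ZZ^{m+1}$ and $\|u\|\leq T$. Thus $H(t)\ll T^C$. Define $B_t$ and $\beta_t$ by
\begin{equation}\label{eq:B}
B_t^{n+1-d}=\frac{A\delta_t}{\|l_t\|},\qquad\beta_t^n=\frac{B_t}{\delta_t}.
\end{equation}
By Lemma \ref{l:uniform}(ii) we have
\begin{equation}\label{eq:sizes}
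B_t=A^{1/(n+1-d)}T^{O(1)},\qquad\beta_t=B_t^{1/n}T^{O(1)}\ll A^{1/n}T^C.
\end{equation}
In particular, $B_t$, $\beta_t$ and $B_t/\beta_t$ eventually exceed any fixed power of $T$. For primitive $x\in E_t$, the lattice $x^\perp\subset E_t^\vee$ of linear forms vanishing at $x$ has rank $n$ and determinant $\|x\|/\delta_t$.

\begin{definition}\label{d:good}
Let $X_t$ be the set of primitive $x\in E_t$ such that
$$
B_t/2<\|x\|\leq B_t\quad\text{and}\quad\lambda_1(x^\perp)\geq\beta_t/K.
$$
Choose $u$ uniformly among the non-zero vectors in $\ZZ^{m+1}$ of norm at most $T$ whose class lies in $U$. Put $t=\varphi(u)$ and choose $x$ uniformly in $X_t$. We call $y=[x]$ a {\em good point}, and we write $\Prob$ and $\EE$ for probability and expectation with respect to this choice. An independent copy of $(u,t,x,y)$ is denoted by $(u',t',x',y')$.
\end{definition}

Good points satisfy \eqref{eq:heights}, by Lemma \ref{l:fibre} and \eqref{eq:sizes}. Furthermore, Minkowski's second theorem gives
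\begin{equation}\label{eq:round}
\lambda_{\max}(x^\perp)\ll K^{n-1}\beta_t\qquad(x\in X_t).
\end{equation}

\begin{lemma}\label{l:equi}
We have $\#X_t\asymp B_t^{n+1}/\delta_t$. For any finite set of places $S'$, the distribution of a good point in $\prod_{v\in S'}Y(\QQ_v)$ converges weakly to $\prod_{v\in S'}\mu_v$ as $A\to\infty$.
\end{lemma}

\begin{proof}
In the basis from Lemma \ref{l:uniform}(ii), the ball $\|x\|\leq B_t$ is an ellipsoid whose semi-axes are $B_tT^{O(1)}$. Hence M\"obius inversion and the Lipschitz principle show that the number of primitive $x$ with $B_t/2<\|x\|\leq B_t$ is asymptotic to a positive constant times $B_t^{n+1}/\delta_t$. They also show that these $x$ are jointly equidistributed in direction and among the primitive classes of $E_t/qE_t$, for any fixed $q$. All of this is uniform in $t$.

If such an $x$ is not in $X_t$, then it lies in the kernel of a primitive $\ell\in E_t^\vee$ with $\|\ell\|<\beta_t/K$. This kernel has rank $n$ and determinant $\delta_t\|\ell\|$, and its last minimum is $O(T^C\beta_t)$, which is less than $B_t$. By \eqref{eq:volume} it contains $O(B_t^n/(\delta_t\|\ell\|))$ vectors of norm at most $B_t$. Applying \eqref{eq:volume} in dyadic ranges, and treating the $\ell$ of norm at most $\lambda_{\max}(E_t^\vee)$ trivially, we obtain
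$$
\sum_{0<\|\ell\|<\beta_t/K}\frac1{\|\ell\|}\ll\delta_t\left(\frac{\beta_t}{K}\right)^n+T^C\ll\frac{B_t}{K^n}.
$$
Thus only a proportion $O(K^{-n})$ of the vectors is discarded, which proves the first claim.

For the second, it suffices to test against products $h=\prod_{v\in S'}h_v$, where $h_\infty$ is smooth and each $h_p$ is locally constant. By compactness there is a modulus $q$, independent of $t$, such that the values $h_p([x])$ are determined by $t$ and $x\bmod qE_t$. The average of $h([x])$ over $X_t$ is therefore $\prod_v\bar h_v(t)+o(1)$, where $\bar h_v(t)$ is the mean of $h_v$ on the fibre over $t$. Each $\bar h_v$ is continuous on $Z(\QQ_v)$, so that $\bar h_v\circ\varphi$ is bounded and continuous off a closed null set. It remains to note that the class of $u$ becomes uniformly distributed in $\prod_{v\in S'}\PP^m(\QQ_v)$ as $T\to\infty$.
\end{proof}

Let $\Lambda_y=\{F\in\ZZ^N:F\cdot\nu(y)=0\}$. The final result of this section explains the choice of $B_t$. Its last part uses products of linear forms in the manner of \cite[Lemma 2.1]{BZ}.

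\begin{lemma}\label{l:minima}
Let $y\neq y'$ be good points over $t,t'$. Then $\lambda_{\max}(\Lambda_y)\ll A^{1/2}T^C$ and
$$
\lambda_{\max}(\Lambda_y\cap\Lambda_{y'})\ll
\begin{cases}
A^{1/2}T^C&\text{if }t\neq t',\\
AK^2&\text{if }t=t'.
\end{cases}
$$
\end{lemma}

\begin{proof}
We use the monomial basis of $W_t$ provided by Lemma \ref{l:uniform}(ii). In it, the map $F\mapsto F_t$ has an integer matrix with entries $O(T^C)$. By Cramer's rule its kernel is spanned over $\QQ$ by integer vectors of norm $O(T^C)$. For $s\in W_t$, Lemma \ref{l:uniform}(i) shows that $Ds$ has an integral preimage, and also a real preimage of norm $O(\|s\|)$. Reducing their difference modulo the kernel, we find $F\in\ZZ^N$ with
\begin{equation}\label{eq:lift}
F_t=Ds,\qquad\|F\|\ll\|s\|+T^C.
\end{equation}

Let $\ell_1,\dots,\ell_n$ realise the successive minima of $x^\perp$, and define $\ell'_1,\dots,\ell'_n$ similarly for $x'$. The forms vanishing at $x$ are spanned over $\QQ$ by the products $\ell_i\omega l_t$, where $\omega$ is a monomial of degree $d-1$. These have norm $O(A^{1/2}T^C)$, by \eqref{eq:sizes} and \eqref{eq:round}. Their lifts \eqref{eq:lift} and the kernel together span $\Lambda_y\otimes\QQ$, whence the first bound.

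If $t\neq t'$ then $F\mapsto(F_t,F_{t'})$ is surjective over $\QQ$, since $\cW$ is very ample. By Cramer's rule its kernel is spanned by integer vectors of norm $O(T^C)$, and some non-zero multiple of any $(s,s')\in W_t\oplus W_{t'}$ has an integral preimage of norm $O(T^C(\|s\|+\|s'\|))$. We obtain the second bound by lifting the pairs $(\ell_i\omega l_t,0)$ and $(0,\ell'_i\omega'l_{t'})$.

Suppose finally that $t=t'$. The forms vanishing at both $x$ and $x'$ are spanned over $\QQ$ by the products $\ell_i\ell_j'\omega l_t$, where $\omega$ is a monomial of degree $d-2$. To check this, take rational coordinates in which $x,x'$ are the first two unit vectors. Every monomial of degree $d$ other than $z_0^d$ and $z_1^d$ is then divisible by some $z_iz_j$ with $i\neq0$ and $j\neq1$. When $n\geq3$ our products have norm $O(A^{2/3}T^C)$. When $n=2$ we have $d=2$ and $\omega=1$, so that \eqref{eq:B} and \eqref{eq:round} bound their norms by
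$$
\ll K^2\beta_t^2\|l_t\|=K^2\,\frac{B_t\|l_t\|}{\delta_t}=AK^2.
$$
In either case the result follows from \eqref{eq:lift}.
\end{proof}

\section{The second moment}\label{s:moment}

The quantity $R(y,y')$ in \eqref{eq:R} measures the correlation between the events $y\in V_F$ and $y'\in V_F$. We estimate its average size, first for points in distinct fibres.

\begin{lemma}\label{l:distinct}
We have $\Prob(t=t')\ll1/T$, and there exists $\eta\in(0,1/2)$ such that
$$
\EE\left[\boldsymbol 1_{t\neq t'}R(y,y')^{1+\eta}\right]\ll1.
$$
\end{lemma}

\begin{proof}
Since $\varphi$ is not constant, one of the forms
$$
\Phi(u,u')=\varphi_i(u)\varphi_j(u')-\varphi_j(u)\varphi_i(u')
$$
is non-zero. We fix it, denote its degree by $b$, and put $\eta=1/(4b)$. Note that $G(t,t')$ divides $\Phi(u,u')$. In particular $t=t'$ forces $\Phi(u,u')=0$, which has probability $O(1/T)$.

After a unimodular change of variables, $\Phi$ contains a term $az^b$ with $a\neq0$, where $z$ is one of the variables. When the other variables are fixed in $\ZZ_p$, the inequality $|\Phi|_p\leq p^{-k}$ confines $z$ to $b$ discs in $\overline\QQ_p$ of radius $(p^{-k}/|a|_p)^{1/b}$. The proportion of residue classes modulo $q$ on which $\Phi$ vanishes is therefore at most $|a|^{1/b}q^{-1/b}\prod_{p\mid q}b$. Hence
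\begin{equation}\label{eq:base}
\Prob\left(q\mid G(t,t')\right)\ll q^{-2\eta}\qquad(q\leq T).
\end{equation}

Now fix $y$ and $t'\neq t$. Both $G(t,t')$ and $\dist_\infty(t,t')^{-1}$ are at most $H(t)H(t')$, which is $O(T^C)$. Thus Lemma \ref{l:uniform}(iii) shows that $G(y,y')\mid DG(t,t')$ and $\dist_\infty(y,y')\gg T^{-C}$. Let $q\mid DG(t,t')$ and $T^{-C}\ll\alpha\leq1$, and consider the $x'\in X_{t'}$ for which
$$
q\mid G(y,[x']),\qquad\dist_\infty(y,[x'])\leq\alpha.
$$
Suppose that $x_0'$ is one of them. For any other, the triangle inequality gives $q\mid G([x_0'],[x'])$ and $\dist_\infty([x_0'],[x'])\leq2\alpha$. By Lemma \ref{l:fibre}, the vector $x'$ then lies within $O(\alpha B_{t'})$ of the line $\RR x_0'$, and it belongs to $\ZZ x_0'+q_1E_{t'}$, where $q_1=q/\gcd(q,D)$. This lattice has determinant $q_1^n\delta_{t'}$ and last minimum $O(T^C)$. By \eqref{eq:volume} and Lemma \ref{l:equi}, such $x'$ make up a proportion $O((\alpha/q)^n)$ of $X_{t'}$.

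Summing over $q$ and dyadic $\alpha$, and recalling that $n\geq2$, we deduce that the average of $R(y,y')^{1+\eta}$ over $x'\in X_{t'}$ is
$$
\ll\sum_{q\mid DG(t,t')}\ \sum_{\alpha}\left(\frac{\alpha}{q}\right)^{n-1-\eta}\ll\sum_{q\mid G(t,t')}q^{\eta-1}.
$$
The terms with $q>T$ contribute $O(1)$, by the divisor bound and the inequalities $1\leq G(t,t')\ll T^C$. By \eqref{eq:base}, the others have expectation $\ll\sum_qq^{-1-\eta}\ll1$.
\end{proof}

Within a single fibre we can afford to lose powers of $K$.

\begin{lemma}\label{l:same}
For any $x\in X_t$ we have
$$
\frac1{\#X_t}\sum_{x'\in X_t\setminus\{\pm x\}}R([x],[x'])\ll K^{n^2}.
$$
\end{lemma}

\begin{proof}
The lattice $\Gamma=E_t/\ZZ x$, with its quotient norm, is dual to $x^\perp$. Thus \eqref{eq:round} gives $\lambda_1(\Gamma)\gg K^{1-n}\beta_t^{-1}$. Write the image of $x'$ in $\Gamma$ as $jz$, where $j=G(x,x')$ and $z$ is primitive. Then $\sin\angle(x,x')=j\|z\|/\|x'\|$, and Lemma \ref{l:fibre} yields
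$$
R([x],[x'])\ll B_t/\|z\|.
$$
Given $z$, there are at most $B_t/\|z\|$ choices for $j$. Each has $O(1)$ corresponding vectors $x'$, since $\|x\|>B_t/2$. We split $\|z\|$ into $O(K)$ dyadic ranges and apply \eqref{eq:packing}. The sum in the lemma is then seen to be
$$
\ll B_t^2\sum_{0<\|z\|\leq B_t}\frac1{\|z\|^2}\ll\frac{KB_t^n}{\lambda_1(\Gamma)^n}\ll K^{n(n-1)+1}\frac{B_t^{n+1}}{\delta_t}.
$$
This suffices, by Lemma \ref{l:equi}.
\end{proof}

Recall \eqref{eq:Q}. For $y\in Y(\QQ)$ and $F\in\ZZ^N$ we put
\begin{align*}
I_y(F)&=AH(y)\,\boldsymbol 1_{F\cdot\nu(y)=0},\\
J_y(F)&=\frac Q\ve\,\boldsymbol 1_{Q\mid F\cdot\nu(y)}\exp\left(-\pi\frac{(F\cdot\nu_\infty(y))^2}{\ve^2A^2}\right).
\end{align*}
Writing $f=\prod_vf_v$, we define our counting function and its localisation by
$$
\cN(F)=\EE\left[f(y)I_y(F)\right],\qquad\cN^\loc(F)=\EE\left[f(y)J_y(F)\right].
$$
Thus $\cN(F)\neq0$ only if $V_F$ contains a good point that lies in every $O_v$. We average over $F$ by means of
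$$
\langle h\rangle=A^{-N}\sum_{F\in\ZZ^N}h(F)e^{-\pi\|F\|^2/A^2}.
$$

\begin{lemma}\label{l:variance}
With $\eta$ as in Lemma \ref{l:distinct}, we have
$$
\limsup_{A\to\infty}\left\langle(\cN-\cN^\loc)^2\right\rangle\ll M^{-\eta}.
$$
\end{lemma}

\begin{proof}
We keep $M$ fixed as $A\to\infty$. Put
$$
\kappa(y,y')=\max\left\{0,\left\langle(I_y-J_y)(I_{y'}-J_{y'})\right\rangle\right\}.
$$
Since $0\leq f\leq1$, expanding the square gives
$$
\left\langle(\cN-\cN^\loc)^2\right\rangle\leq\EE\left[\kappa(y,y')\right]=\Sigma^{(1)}+\Sigma^{(2)}+\Sigma^{(3)}.
$$
Here $\Sigma^{(1)}$ is the contribution from $t\neq t'$, while $\Sigma^{(2)}$ comes from distinct points in the same fibre and $\Sigma^{(3)}$ comes from $y=y'$.

For $y\neq y'$ we abbreviate $G=G(y,y')$, $\theta=\dist_\infty(y,y')$ and $R=G/\theta$, and we put $g=\gcd(G,Q)$. The map $F\mapsto(F\cdot\nu(y),F\cdot\nu(y'))$ takes $\ZZ^N$ onto the lattice generated by $(1,a)$ and $(0,G)$, for some $a\in\ZZ$. It follows that
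\begin{equation}\label{eq:dets}
\det\Lambda_y=H(y),\qquad\det(\Lambda_y\cap\Lambda_{y'})=\frac{H(y)H(y')}{R}.
\end{equation}
It also follows that the condition $Q\mid F\cdot\nu(y')$ defines a sublattice of index $Q/g$ in $\Lambda_y$. Together with $Q\mid F\cdot\nu(y)$, it defines a sublattice of index $Q^2/g$ in $\ZZ^N$.

\subsubsection*{Analysis of $\Sigma^{(1)}$}

By Lemma \ref{l:minima}, the lattice $\Lambda_y\cap\Lambda_{y'}$ and the two sublattices just described have last minimum $O(QA^{1/2}T^C)$. We apply Lemma \ref{l:poisson} to each of them, after absorbing the Gaussian factors from $J_y$ and $J_{y'}$ into the norm. On $\Lambda_y\otimes\RR$, the quadratic form $\|F\|^2+\ve^{-2}(F\cdot\nu_\infty(y'))^2$ has determinant $1+\theta^2/\ve^2$. On $\RR^N$, the form
$$
\|F\|^2+\ve^{-2}(F\cdot\nu_\infty(y))^2+\ve^{-2}(F\cdot\nu_\infty(y'))^2
$$
has determinant $\ve^{-4}(\theta^2+2\ve^2+\ve^4)$. Up to factors $1+O_M(A^{-1/3})$, the averages $\langle I_yI_{y'}\rangle$, $\langle I_yJ_{y'}\rangle$ and $\langle J_yJ_{y'}\rangle$ are therefore equal to
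$$
\frac G\theta,\qquad\frac g{\sqrt{\theta^2+\ve^2}},\qquad\frac g{\sqrt{\theta^2+2\ve^2+\ve^4}},
$$
respectively. These three numbers are in decreasing order, whence
$$
\kappa(y,y')\leq\frac G\theta-\frac g{\sqrt{\theta^2+\ve^2}}+O_M(A^{-1/3}R).
$$
If $R\leq M$ then $G\leq M$ and $\theta\geq1/M$. In this case $g=G$, and the difference of the first two terms is at most $R\ve^2/\theta^2\leq1/M$. If $R>M$ then this difference is at most $R\leq M^{-\eta}R^{1+\eta}$. Lemma \ref{l:distinct} now gives
\begin{equation}\label{eq:S1}
\limsup_{A\to\infty}\Sigma^{(1)}\ll M^{-\eta}.
\end{equation}

\subsubsection*{Analysis of $\Sigma^{(2)}$}

Here we seek no cancellation. Since $I_y\geq0$ and $0\leq J_y\leq Q/\ve$, we have
\begin{equation}\label{eq:crude}
\kappa(y,y')\leq\langle I_yI_{y'}\rangle+O_M(1).
\end{equation}
The Gaussian sum in Lemma \ref{l:poisson} increases with $X$. In view of Lemma \ref{l:minima}, we may bound its value at $X=A$ by its value at a suitable $X\asymp AK^2$. By \eqref{eq:dets} this yields
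$$
\langle I_yI_{y'}\rangle\ll\frac{A^2H(y)H(y')}{A^N}\cdot\frac{(AK^2)^{N-2}}{\det(\Lambda_y\cap\Lambda_{y'})}\leq K^{2N}R.
$$
It follows from Lemmas \ref{l:distinct} and \ref{l:same}, together with \eqref{eq:KT}, that
\begin{equation}\label{eq:S2}
\Sigma^{(2)}\ll_MK^{2N+n^2}\Prob(t=t')\ll\frac1K.
\end{equation}

\subsubsection*{Analysis of $\Sigma^{(3)}$}

Lemmas \ref{l:poisson} and \ref{l:minima} show that $\langle I_y^2\rangle\ll AH(y)$. Moreover, Lemma \ref{l:fibre}, \eqref{eq:B} and Lemma \ref{l:equi} give
$$
AH(y)\asymp\frac{AB_t^d}{\|l_t\|}=\frac{B_t^{n+1}}{\delta_t}\asymp\#X_t.
$$
Given $y$ and $t'=t$, the probability that $y'=y$ is $2/\#X_t$. Since \eqref{eq:crude} still applies, we obtain $\Sigma^{(3)}\ll_M\Prob(t=t')\ll1/T$. Combining this with \eqref{eq:S1} and \eqref{eq:S2} proves the lemma.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

Lemma \ref{l:distinct} also contains the information that we need about the large primes.

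\begin{lemma}\label{l:product}
The product $\prod_p\gamma_p$ converges.
\end{lemma}

\begin{proof}
Fix $P$ and $j$. The function
$$
h(y,y')=\prod_{p\leq P}\min\{p^j,\dist_p(y,y')^{-1}\}
$$
is bounded and continuous, and it is at most $R(y,y')$ at distinct rational points. By Lemma \ref{l:distinct} we have $\limsup_{A\to\infty}\EE[h(y,y')]\ll1$, uniformly in $P$ and $j$. By Lemma \ref{l:equi}, the limit is the integral of $h$ against $\prod_{p\leq P}(\mu_p\times\mu_p)$. The result follows on letting $j\to\infty$ and then $P\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Densities refer to the boxes $|F|\leq A$. We shall use the fact that the image of such a box under $F\mapsto(F/A,(F)_p)$ becomes equidistributed in $\cB_\infty\times\prod_{p\leq M}\cB_p$, for any fixed $M$.

Fix $S$ and the sets $O_v$ as in Section \ref{s:local}, and let $P$ exceed all the primes in $S$. Call $F$ {\em $P$-admissible} if $V_F(\QQ_v)$ meets $O_v$ for $v=\infty$ and for all primes $v\leq P$. Put
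$$
\tau_P=4\Big(\prod_{p>P}\gamma_p-1\Big),
$$
which tends to $0$ as $P\to\infty$, by Lemma \ref{l:product}. We claim that
\begin{equation}\label{eq:claim}
\limsup_{A\to\infty}\frac{\#\{|F|\leq A:F\text{ is $P$-admissible},\ \cN(F)=0\}}{(2A)^N}\leq\tau_P.
\end{equation}

Let $\xi>0$ and $M>P$. For $|F|\leq A$, the functions $y\mapsto f(y)J_y(F)$ form a bounded equicontinuous family on $Y(\RR)\times\prod_{p\leq M}Y(\QQ_p)$. Hence Lemma \ref{l:equi} gives
\begin{equation}\label{eq:Nloc}
\cN^\loc(F)=\sigma_\infty(F/A)\prod_{p\leq M}\sigma_p(F)+o(1),
\end{equation}
uniformly for $|F|\leq A$. By Lemma \ref{l:lower} there is a constant $c>0$, independent of $M$, such that
$$
\sigma_\infty(F/A)\prod_{p\leq P}\sigma_p(F)\geq c
$$
for every $P$-admissible $F$ outside a proportion $\xi+o(1)$ of the box. By Lemma \ref{l:padic}, the product $\prod_{P<p\leq M}\sigma_p$ has mean $1$ and variance at most $\tau_P/4$. Chebyshev's inequality shows that it is at least $1/2$ outside a proportion $\tau_P+o(1)$ of the box.

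For all the remaining $P$-admissible $F$ we have $\cN^\loc(F)\geq c/3$ once $A$ is large, by \eqref{eq:Nloc}. The Gaussian weight is at least $e^{-\pi N}$ on the box. Lemma \ref{l:variance} therefore shows that those with $\cN(F)=0$ form a proportion $O(c^{-2}M^{-\eta})+o(1)$ of it. Thus the left hand side of \eqref{eq:claim} is at most $\tau_P+\xi+O(c^{-2}M^{-\eta})$. The claim follows on letting $M\to\infty$ and then $\xi\to0$.

To prove (i), take $S=\emptyset$. By the last part of Lemma \ref{l:lower}, the $P$-admissible $F$ have density $c_\infty\prod_{p\leq P}c_p$. They include every $F$ with $V_F(\QQ)\neq\emptyset$. By \eqref{eq:claim}, those with $V_F(\QQ)=\emptyset$ have upper density at most $\tau_P$. Letting $P\to\infty$, we find that the density in (i) exists and equals $\prod_vc_v$. Lemmas \ref{l:padic} and \ref{l:product} give $\prod_pc_p>0$. We also have $c_\infty>0$, since a real hyperplane meeting $Y(\RR)$ transversally at some point still meets it after a small perturbation.

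To prove (ii), cover $Y(\QQ_v)$ by finitely many open balls of radius $\vartheta/2$, for each $v\in S$. For each of the finitely many choices $(O_v)_{v\in S}$, apply \eqref{eq:claim} and let $P\to\infty$. We deduce that, with $o(A^N)$ exceptions in total, if $V_F$ is everywhere locally soluble and $V_F(\QQ_v)$ meets $O_v$ for all $v\in S$, then $V_F$ contains a good point lying in all these balls. Since good points satisfy \eqref{eq:heights}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:products}]
We may suppose that $d_1\leq n_1$. If $d_1=1$ then the equation is linear in a block of at least two variables. It is then soluble over every field, and there is nothing to prove. Otherwise we take
$$
Z=\PP^{n_2}\times\dots\times\PP^{n_k},\qquad\cE=\cO_Z^{n_1+1},\qquad\cL=\cO(d_2,\dots,d_k),\qquad d=d_1.
$$
Then $\cW$ is a direct sum of very ample line bundles, and so it is very ample. The result follows from Theorem \ref{t:main}, applied with the monomial basis and $S=\emptyset$.
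\end{proof}

\begin{proof}[Proof of Theorem \ref{t:conics}]
Write $e_i=2a_i+b$ with $b\in\{0,1\}$. We take $Z=\PP^m$ and $d=n=2$, together with $\cE=\bigoplus_i\cO(-a_i)$ and $\cL=\cO(b)$. Then
$$
\cW=\bigoplus_{0\leq i\leq j\leq2}\cO\left(\frac{e_i+e_j}2\right)
$$
is very ample, and Theorem \ref{t:main} applies with the monomial basis. Any $y\in Y(\QQ)$ is represented by primitive vectors $t\in\ZZ^{m+1}$ and $x\in\ZZ^3$. The vector formed by the basis monomials at $(t,x)$ is also primitive, so that $|t|\leq H(\pi(y))$ and $|x|^2\leq H(y)$. The required bounds now follow from \eqref{eq:heights}.
\end{proof}

\end{document}
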